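\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=32mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\ptl}{\partial}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\hhh}{\mathcal{H}}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\Leb}{\mathcal{L}^3}
\newcommand{\Sg}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\nuh}{\nu_h}
\DeclareMathOperator{\divv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

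\begin{document}

\title[Sets of finite perimeter with prescribed mean curvature]{Characteristic curves of sets of finite perimeter with prescribed mean curvature in contact sub-Riemannian three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a set of locally finite perimeter with continuous prescribed mean curvature $f$ in a three-dimensional contact sub-Riemannian manifold. Assuming neither regularity of $\ptl E$ nor any minimizing property, we prove that almost every point of $\ptl E$ lies on a characteristic curve of class $C^2$ and curvature $f$. More precisely, the perimeter measure is a superposition of characteristic curves, and almost all of them are $C^2$ outside a closed null set of parameters. Examples in the Heisenberg group $\hh^1$ show that both the exceptional curves and the exceptional parameters occur.
\end{abstract}

\maketitle

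\section{Introduction}

Galli and Ritor\'e \cite{GR} studied the functional
\begin{equation}\label{eq:J}
\mathcal{J}(E,B)=P(E,B)-\int_{E\cap B}f
\end{equation}
in a domain $\Om$ of a three-dimensional contact sub-Riemannian manifold. Here $P(E,B)$ is the sub-Riemannian perimeter of $E$ in an open set $B\Subset\Om$, and $f\in C^0(\Om)$. In their terminology, a set of locally finite perimeter has \emph{prescribed mean curvature $f$} when it is a critical point of $\mathcal{J}$ for the flows of compactly supported vector fields. They proved in \cite[Thm.~4.1]{GR} that, if $\ptl E$ is moreover a $C^1$ surface, then the horizontal curves foliating its regular part, called characteristic curves, are of class $C^2$.

For $C^1$ graphs over the $xy$-plane in $\hh^1$ this is due to Cheng, Hwang and Yang \cite{CHY}; related results were obtained by Pauls \cite{Pa} and by Capogna, Citti and Manfredini \cite{CCM}. The $C^1$ hypothesis has since been weakened. Galli \cite{Ga} treated boundaries that are both Euclidean Lipschitz and intrinsically regular, and Giovannardi and Ritor\'e \cite{GiR} obtained the sub-Finsler version in $\hh^1$. For $f=0$ in $\hh^1$, Nicolussi Golo and Serra Cassano \cite{NS} dealt with all intrinsic graphs of Euclidean Lipschitz functions, and with Vedovato \cite{NSV} they studied a class of Sobolev intrinsic graphs. In all these works the boundary is assumed to be locally a graph with some Euclidean regularity.

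Our purpose is to remove every assumption on the boundary. A set of locally finite perimeter has a measurable horizontal unit normal $\nuh$. Rotating it by a right angle gives a measurable field $Z$, whose integral curves are the characteristic curves. Theorem~\ref{th:main} says the following.

\begin{quotation}
Let $E$ be any set of locally finite perimeter with prescribed mean curvature $f\in C^0(\Om)$. Then its perimeter measure is a superposition of characteristic curves. Almost every characteristic curve is of class $C^2$, with curvature $f$, on an open set of parameters of full measure. In particular, almost every point of $\ptl E$ is interior to a $C^2$ characteristic curve of curvature $f$.
\end{quotation}

One might hope that \emph{all} characteristic curves are $C^2$. This is false. Example~\ref{ex:envelope} is an entire area-stationary intrinsic graph in $\hh^1$, with continuous horizontal normal, containing a characteristic curve that is $C^2$ on no interval. In Example~\ref{ex:corners}, a non-negligible family of characteristic curves has corners accumulating at an arbitrarily given compact null set. On the other hand, Proposition~\ref{prop:C1} gives a condition under which there are no exceptions, and it contains \cite[Thm.~4.1]{GR}. Throughout, critical point means that the derivative of $\mathcal{J}$ exists and is zero, as in \cite{GR}. We make no claim about minimizers for which this derivative fails to exist.

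The proof in \cite{GR} uses the flow of $Z$ as a system of coordinates. Here $\ptl E$ need not be a topological surface and no flow is available. We prove instead a decay estimate for an excess, following the scheme of De Giorgi and Allard \cite{Al}, in which the derivative of $\chi_E$ along the Reeb field is treated as an error term. The estimate is linear in this error. As a consequence, the mean excess at scale $r$ is $o(r)$ on suitable sets, which is exactly what a commutator argument in the style of DiPerna and Lions \cite{DL} requires. To rule out concentration of the excess we project onto a plane and use the covering of planar sets by Lipschitz stripes due to Alberti, Cs\"ornyei and Preiss \cite{ACP}. The use of planar projections and planar non-concentration estimates to get inequalities of Michael--Simon type appears in De Philippis and Pigati \cite{DP}, who build on ideas of Almgren and Alberti. The curves themselves come from Smirnov's theorem \cite{Sm}.

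Section~\ref{sec:prelim} fixes notation. In Section~\ref{sec:pmc} we derive the equations satisfied by a critical point, and in Section~\ref{sec:decay} we prove the decay estimate. Theorem~\ref{th:main} is proved in Section~\ref{sec:main}. Section~\ref{sec:cons} contains consequences and the two examples.

\section{Preliminaries}\label{sec:prelim}

\subsection{Contact sub-Riemannian manifolds}
Let $M$ be a smooth $3$-manifold with a contact form $\omega$, Reeb field $T$, and a smooth metric on $\hhh=\ker\omega$. We extend the metric to a Riemannian metric $g$ for which $T$ is a unit normal to $\hhh$. Its volume element is $dM$ and its Levi-Civita connection is $D$. We orient $\hhh$ by $d\omega$ and write $J$ for the positive rotation of $\hhh$ by a right angle. For a horizontal curve, $\nabla_{\ga'}\ga'$ denotes the horizontal part of $D_{\ga'}\ga'$; it is the acceleration for the sub-Riemannian connection used in \cite{GR}. A horizontal $C^2$ curve of unit speed has \emph{curvature $f$} if
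\begin{equation}\label{eq:ode}
\nabla_{\ga'}\ga'+f(\ga)\,J(\ga')=0.
\end{equation}

\subsection{Perimeter and characteristic curves}
The perimeter $P(E,B)$ is the supremum of $\int_E\divv U\,dM$ over smooth horizontal fields $U$ with compact support in $B$ and $|U|\le1$. If it is locally finite in $\Om$, it defines a Radon measure $\mu$, and there is a horizontal unit field $\nuh$, the inner normal, with $\int_E\divv U\,dM=-\int g(U,\nuh)\,d\mu$ for all compactly supported horizontal $U$. We write $\ptl E$ for the support of $\mu$, fix a Borel representative of $\nuh$, and put $Z=J(\nuh)$.

A \emph{characteristic curve} is a Lipschitz curve $\ga:[0,L_\ga]\to\ptl E$, $L_\ga>0$, with $\ga'=Z(\ga)$ a.e. An \emph{admissible family} is a $\sigma$-finite Borel measure $\pi$ on the space of Lipschitz curves, concentrated on characteristic curves, such that
\begin{equation}\label{eq:adm}
\int\!\!\int_0^{L_\ga}u(\ga(s))\,ds\,d\pi(\ga)\le\int u\,d\mu\qquad\text{for all Borel }u\ge0.
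\end{equation}
The family is \emph{complete} if equality always holds. By \eqref{eq:adm}, almost every curve spends zero time in a given $\mu$-null set, so these notions do not depend on the representative of $\nuh$.

We shall use Smirnov's theorem \cite[Thms.~A and C]{Sm}: if a finite vector measure $V$ in $\rr^3$ has as divergence a finite measure, then there is a measure $\pi$ on curves of finite length, parameterized by Euclidean arc length, such that $V=\int\ga_\#(\ga'ds)\,d\pi$ and $|V|=\int\ga_\#(ds)\,d\pi$.

\subsection{The Heisenberg group}
Points of $\hh^1$ are written $(z,t)$, with $z=(x,y)=(x_1,x_2)$. We put $z\wedge z'=xy'-yx'$. The product is $(z,t)(z',t')=(z+z',t+t'-z\wedge z')$, the contact form is $\omega_0=dt+x\,dy-y\,dx$, and
\[
X=\ptl_x+y\ptl_t,\qquad Y=\ptl_y-x\ptl_t,\qquad T=\ptl_t,\qquad [X,Y]=-2T.
\]
We identify $v_1X+v_2Y$ with $v\in\rr^2$ and write $\nabla_h\phi=(X\phi,Y\phi)$. Balls $B(p,r)$ are open and refer to the left-invariant distance $d$ given by the norm $(|z|^4+4t^2)^{1/4}$; we put $B_r=B(0,r)$. This distance does not exceed the Carnot--Carath\'eodory distance. For a matrix $A$ with $\det A>0$, the map $\Phi_A(z,t)=(Az,t\det A)$ is an automorphism with Lipschitz constant $\|A\|$. Rotations and the dilations $\delta_r=\Phi_{rI}$ are special cases. Lebesgue measure is $\Leb$.

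We also use the volume-preserving coordinates $(x,y,\tau)$, with $\tau=t+xy$. In them
\[
X=\ptl_x+2y\,\ptl_\tau,\qquad Y=\ptl_y,\qquad T=\ptl_\tau .
\]
The projection along $Y$ is $\Pi(x,y,\tau)=(x,\tau)$.

\subsection{Darboux charts}\label{sub:chart}
Multiplying $\omega$ by a positive constant multiplies $P$ and $dM$ by that constant, and changes neither $Z$ nor \eqref{eq:ode}. After doing so, Darboux's theorem and a map $\Phi_A$ give coordinates centered at any given point in which $\omega=\omega_0$ and the matrix $G$ of $g$ in the frame $X,Y$ satisfies $G(0)=I$. By a \emph{chart} we mean a small ball $O\Subset\Om$ about $0$ in such coordinates, on which $\|G^{\pm1/2}\|\le2$. In a chart, $|v|$ is the Euclidean norm of $v\in\rr^2$. Thus $Z=(Z_1,Z_2)$ satisfies $|G^{1/2}Z|=1$ and $1/2\le|Z|\le2$.

For $B(p,r)\subset O$, $v\in\rr^2$ and $c\in\rr$, let
\[
e(p,r;v,c)=\frac1{r^3}\int_{B(p,r)}\Big\{|Z-v|^2+\frac{\big(v\wedge(z-z(p))-c\big)^2}{r^2}\Big\}\,d\mu .
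\]
We define the \emph{excess} and the \emph{pointed excess} by
\[
\Ex(p,r)=\min_{1/2\le|v|\le2,\ c\in\rr}e(p,r;v,c),\qquad e(p,r)=e(p,r;Z(p),0).
\]
Then $\Ex\le e$, and
\begin{equation}\label{eq:mono}
\Ex(q,s)\le(r/s)^5\,\Ex(p,r)\qquad\text{if }B(q,s)\subset B(p,r),\ s\le r.
\end{equation}

The standard Heisenberg perimeter measure of $E$ in $O$ is $|Z|\mu$, and the corresponding normal is a rotation of $Z/|Z|$; see (S1) below. Franchi, Serapioni and Serra Cassano \cite[Thm.~4.1 and \S7]{FSS} proved that almost every point $p$ is a Lebesgue point of this normal, and that the blow-ups of the perimeter measure at $p$ converge to the perimeter measure of the vertical half-space with the same normal. Consequently
\begin{equation}\label{eq:blowup}
\lim_{r\to0}e(p,r)=0\quad\text{and}\quad\liminf_{r\to0}r^{-3}\mu(B(p,r))>0\qquad\text{for $\mu$-a.e. }p\in O.
\end{equation}

\section{Sets with prescribed mean curvature}\label{sec:pmc}

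Let $f\in C^0(\Om)$. Following \cite[\S3]{GR}, a set $E$ of locally finite perimeter has \emph{prescribed mean curvature $f$} if $s\mapsto\mathcal{J}(\varphi_s(E),B)$ has derivative zero at $s=0$, for every open $B\Subset\Om$ and the flow $\varphi_s$ of every smooth vector field with compact support in $B$. In particular, this function is finite near $s=0$.

\begin{proposition}\label{prop:first}
Let $E$ have prescribed mean curvature $f$. Then $E$ has locally finite Riemannian perimeter. Let $\Sg$ be its Riemannian reduced boundary, $d\Sg$ the area measure on it, $N$ the inner unit normal, and $N_h$ the horizontal part of $N$. Then $\mu=|N_h|\,d\Sg$, the set $\Sg_0=\{N_h=0\}$ has zero area, and
\begin{equation}\label{eq:first}
\int_\Sg\big\{S(\omega(U))+d\omega(U,S)+|N_h|\,g(D_ZU,Z)+f\,g(U,N)\big\}\,d\Sg=0
\end{equation}
for all smooth compactly supported $U$. Here $S=|N_h|\,T-g(N,T)\,\nuh$, and $|N_h|$ is the $g$-norm.
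\end{proposition}

\begin{proof}
Take $U=X$ near a point $p$ of a chart. For small $s\ne0$ the set $\varphi_s(E)$ has finite perimeter near $p$. Hence the derivative of $\chi_E$ along $Y_s=(\varphi_{-s})_*Y=Y+s[X,Y]+O(s^2)$ is a measure near $p$. As $X,Y,Y_s$ form a frame there, $\chi_E\in BV_{loc}$. The Gauss--Green formula gives $\mu=|N_h|\,d\Sg$ and $\nuh=N_h/|N_h|$.

For any vectors $e_1,e_2$ spanning a plane with unit normal $N$, the $g$-norm of $\omega(e_2)e_1-\omega(e_1)e_2$ is $|N_h|$ times the area of the parallelogram they span. Taking $e_1,e_2$ orthonormal and tangent to $\Sg$, the area formula gives
\begin{equation}\label{eq:area}
P(\varphi_s(E),B)=\int_{\Sg\cap B}\big|(\varphi_s^*\omega)(e_2)\,e_1-(\varphi_s^*\omega)(e_1)\,e_2\big|_{\varphi_s^*g}\,d\Sg .
\end{equation}
The integrand is uniformly Lipschitz in $s$. Off $\Sg_0$ we choose $(e_1,e_2)=(Z,S)$, and its derivative at $s=0$ is $(\mathcal{L}_U\omega)(S)+|N_h|\,g(D_ZU,Z)$, where $\mathcal{L}_U\omega=d(\omega(U))+d\omega(U,\cdot)$. On $\Sg_0$ the integrand is $|s|\,\big|\mathcal{L}_U\omega|_\hhh\big|+O(s^2)$. The derivative of $\int_{\varphi_s(E)\cap B}f$ is $-\int_\Sg f\,g(U,N)\,d\Sg$, see \cite[Prop.~17.8]{Ma}.

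The two one-sided derivatives of $\mathcal{J}$ therefore differ by $2\int_{\Sg_0}\big|\mathcal{L}_U\omega|_\hhh\big|\,d\Sg$, which must be zero. For horizontal $U$ this integrand is positive wherever $U\neq0$. Hence $\Sg_0$ has zero area, and \eqref{eq:first} follows.
\end{proof}

For $C^1$ surfaces, \eqref{eq:first} is the first variation formula in \cite[\S2.4]{GR}, where $S$ has the opposite sign. We now write it in a chart $O$. Put $\Delta=(\det G)^{1/2}$, so that $dM=\Delta\,\Leb$ and $\nuh\wedge Z=1/\Delta$. For $V\in\{X,Y,T\}$, the distributional derivative $V\chi_E$, taken with respect to $\Leb$, is $\Delta^{-1}g(V,N)\,d\Sg$. Thus
\[
X\chi_E=Z_2\,\mu,\qquad Y\chi_E=-Z_1\,\mu,\qquad\sigma:=2\,T\chi_E=d\omega(Z,S)\,d\Sg .
\]
Since $\Sg_0$ has zero area, $\sigma=a\mu$ for some $a\in L^1(O,\mu)$.

Let $V_i$ be the horizontal field with $g(V_i,\cdot)=dx_i$ on $\hhh$, and let $\phi\in C_0^\infty(O)$. We insert $U=\phi V_i$ in \eqref{eq:first}. As $d\omega(\nuh,S)=0$, we obtain the $\rr^2$-valued identity
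\begin{equation}\label{eq:hor}
\int(Z\phi)\,Z\,d\mu+\int\phi\,(aZ+h)\,d\mu=0,\qquad h_i=g(D_ZV_i,Z)-f\,g(V_i,J(Z)).
\end{equation}
Observe that $h(p)$ is a continuous function of $(p,Z(p))$. Inserting $U=\phi T$ gives
\[
\int T\phi\,d\mu=\int g(N,T)\,(\nuh\phi-f\phi)\,d\Sg-\int\phi\,g(D_ZT,Z)\,d\mu .
\]
So there is a constant $C_0$ such that, for any measure $\la\ge C_0\,d\Sg$ and all test functions $\phi$,
\begin{itemize}
\item[(S1)] $X\chi_E=Z_2\mu$, $Y\chi_E=-Z_1\mu$, and $\sigma=2T\chi_E$ is a measure with $|\sigma|\le\la$;
\item[(S2)] $\big|\int(Z\phi)\,Z\,d\mu\big|\le\int|\phi|\,d\la$;
\item[(S3)] $\big|\int T\phi\,d\mu\big|\le\int(|\phi|+|\nabla_h\phi|)\,d\la$.
\end{itemize}
Unless otherwise stated we take
\begin{equation}\label{eq:lambda}
\la=C_0\,d\Sg+\Leb .
\end{equation}
The term $\Leb$ is added for use in Lemma~\ref{lem:curves}.

We call \emph{system} any quadruple $(E,\mu,Z,\la)$ in an open subset of $\hh^1$ satisfying (S1)--(S3), with $\mu,\la$ finite measures and $1/2\le|Z|\le2$. By (S1) and $[X,Y]=-2T$, every system satisfies
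\begin{equation}\label{eq:div}
\int Z\phi\,d\mu=-\int\phi\,d\sigma .
\end{equation}
Left translations and rotations take systems to systems. So does $\delta_{1/r}$ for $r\le1$, if we keep the values of $Z$ and multiply the images of $\mu$ and $\la$ by $r^{-3}$ and $r^{-2}$. So does $\Phi_A$ for $\|A^{\pm1}\|\le2$, provided $1/2\le|AZ|\le2$, if we replace $Z$ by $AZ$ and multiply the images of $\mu$ and $\la$ by $\det A$ and by an absolute constant.

\section{Decay of the excess}\label{sec:decay}

We fix a chart $O$ for a set $E$ with prescribed mean curvature, and put $\theta=2^{-11}$. The letter $C$ denotes constants that do not depend on points or radii.

\begin{proposition}\label{prop:decay}
There are $\eps_0\in(0,1)$ and $C$ with the following property. Let $B(p,r)\subset O$, $r\le1$, and $\Ex(p,r)\le\eps_0$. If $\La\ge1$ and $\la'$ is a measure with $\la\le\La\mu+\la'$, then
\begin{equation}\label{eq:decay}
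\Ex(p,\theta r)\le\theta^3\,\Ex(p,r)+C\big(\La^2r^2+r^{-2}\la'(B(p,r/12))\big).
\end{equation}
\end{proposition}

No density bound is assumed. An upper bound is in fact automatic:
\begin{equation}\label{eq:mass}
\mu(B(p,r/2))\le Cr^3\,(1+\Ex(p,r)).
\end{equation}
To see this, integrate $1/4\le|v|^2\le2\,v\cdot Z+|Z-v|^2$ against a cut-off function $\zeta$, and note that $|\int\zeta Z\,d\mu|\le\int|\nabla_h\zeta|\,d\Leb\le Cr^3$ by (S1).

The proof of the proposition needs three lemmas. The first is a form of the covering theorem in \cite{ACP}, whose argument we reproduce.

\begin{lemma}\label{lem:stripes}
Let $F\subset\rr^2$ be compact and $\alpha>|F|^{1/2}$. There are smooth functions $\psi_1,\psi_2:\rr^2\to[0,C\alpha]$ such that
\[
4|\ptl_\tau\psi_1|\le\ptl_x\psi_1\le1,\qquad|\ptl_x\psi_2|\le4\,\ptl_\tau\psi_2\le4,
\]
and $\ptl_x\psi_1+\ptl_\tau\psi_2\ge1$ on $F$.
\end{lemma}

\begin{proof}
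By rescaling $\tau$ and $\psi_2$, it is enough to prove the statement with $1$ in place of $4$. Cover a neighborhood of $F$ by $n$ squares of a grid of side $b$, with $nb^2\le\alpha^2$. Order their centers by $(x,\tau)\preceq(x',\tau')$ if $|\tau'-\tau|\le x'-x$. Remove chains with at least $\sqrt n$ elements as long as possible; this takes at most $\sqrt n$ steps. Removing repeatedly the minimal elements splits the remaining centers into at most $\sqrt n$ antichains. A chain lies on a $1$-Lipschitz graph over the $x$-axis, and an antichain on a $1$-Lipschitz graph over the $\tau$-axis.

The squares centered on the chains are covered by stripes $\{|\tau-u_j(x)|\le b\}$, $j\le\sqrt n$, with $u_j$ $1$-Lipschitz. Reordering pointwise, we may assume $u_1\le u_2\le\cdots$. Put $\tilde u_1=u_1$ and $\tilde u_{j+1}=\max\{u_{j+1},\tilde u_j+2b\}$. The stripes around the $\tilde u_j$ have disjoint interiors and cover the previous ones. The function
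\[
\psi_2=\sum_j\min\{(\tau-\tilde u_j(x)+b)^+,2b\}
\]
takes values in $[0,2\alpha]$. Almost everywhere it satisfies $|\ptl_x\psi_2|\le\ptl_\tau\psi_2\le1$, with $\ptl_\tau\psi_2=1$ on the stripes. Define $\psi_1$ in the same way from the antichains, and mollify both functions.
\end{proof}

We regard $\psi_i$ as a function on $\hh^1$ by composing with $\Pi$. Since $|y|\le1$ on $B_1$, there we have
\begin{equation}\label{eq:psi}
Y\psi_i=0,\quad0\le X\psi_1\le\tfrac32,\quad|X\psi_2|\le6\,T\psi_2\le6,\quad 2X\psi_1+T\psi_2\ge1\ \text{on }\Pi^{-1}(F).
\end{equation}

For any system, $\chi_E\in BV_{loc}$, so we can slice along $Y$ \cite[\S3.11]{AFP}. For a.e.\ $(x,\tau)$ the slice of $E$ is locally a finite union of intervals. The measure $|Z_1|\mu=|Y\chi_E|$ is the integral, with respect to $dx\,d\tau$, of the counting measures of their endpoints, with $Z_1>0$ at right endpoints and $Z_1<0$ at left endpoints. Given a Borel set $A$, the slices with an endpoint in $A$ thus form a set of area at most $2\mu(A)$. By inner regularity,
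\begin{equation}\label{eq:proj}
\inf\Big\{\int_{A\setminus\Pi^{-1}(F)}|Z_1|\,d\mu:\ F\text{ compact},\ |F|\le2\mu(A)\Big\}=0.
\end{equation}

\begin{lemma}\label{lem:sob}
For a system in $B_1$, a Borel set $A\subset B_1$, and $0\le u\in C_0^\infty(B_1)$,
\[
\int_Au\,d\mu\le C\mu(A)^{1/2}\Big\{\int(|Zu|+|Tu|)\,d\mu+\int(u+|\nabla_hu|)\,d\la\Big\}+C\int u\,d\la .
\]
\end{lemma}

\begin{proof}
Let $R$ be the expression in braces, and assume $\mu(A)>0$. Take $F$ as in \eqref{eq:proj} and apply Lemma~\ref{lem:stripes} with $\alpha=2\mu(A)^{1/2}$. The first component of (S2) with $\phi=u\psi_1$, and (S3) with $\phi=u\psi_2$, give
\[
\int u\,Z_1^2\,X\psi_1\,d\mu\le C\alpha R,\qquad\int u\,T\psi_2\,d\mu\le C\alpha R+6\int u\,d\la .
\]
By \eqref{eq:psi} and \eqref{eq:proj}, $\int_Au\,Z_1^2\,d\mu\le C\alpha R+C\int u\,d\la$. A rotation gives the same bound for $Z_2^2$, and $Z_1^2+Z_2^2\ge1/4$.
\end{proof}

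\begin{lemma}\label{lem:cacc}
Consider a system in $B_1$ with $\mu(B_1)\le M_0$, $\big||Z|-1\big|\le\La\le1/14$, $\la\le\La\mu+\la'$ and $\la'(B_1)\le1$. Let $|v|=1$ and $\ell=v\wedge z-c$. Then, with $C$ depending only on $M_0$,
\[
\int_{B_{1/4}}|Z-v|^2d\mu\le C\Big\{\int_{B_1}\ell^2d\mu+\Big(\int_{B_1}|Z-v|^2d\mu\Big)^2+\La^2+\la'(B_1)\Big\}.
\]
\end{lemma}

\begin{proof}
We may assume $v=X$, so that $\ell=y-c$ and $Z\ell=Z_2$. We may also assume $|c|\le2$, since otherwise $|\ell|\ge1$. Use the second component of (S2) with $\phi=\zeta^2\ell$, where $\zeta$ is a cut-off function equal to $1$ on $B_{1/2}$. Young's inequality gives
\begin{equation}\label{eq:tilt}
\int_{B_{1/2}}Z_2^2\,d\mu\le C\Big\{\int_{B_1}\ell^2d\mu+\La^2+\la'(B_1)\Big\}.
\end{equation}
Where $Z_1>-1/2$ we have $|Z-v|^2\le C(Z_2^2+\La^2)$. It remains to bound the measure of the set $A=B_{1/4}\cap\{Z_1\le-1/2\}$, on which the orientation is reversed.

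Assume $\mu(A)>0$ and take $F$, $\alpha$, $\psi_i$ as in the previous proof. Now let $0\le\zeta\le1$ be supported in $B_{1/2}$ and equal to $1$ on $B_{1/4}$. Put
\[
\kappa=1-7\La,\qquad R=\La+\la(B_1)+\int_{B_1}|1-Z_1|\,d\mu .
\]
Since $2(1-Z_1)=|Z-v|^2+1-|Z|^2$,
\begin{equation}\label{eq:R}
R\le C\Big\{\La+\la'(B_1)+\int_{B_1}|Z-v|^2d\mu\Big\}.
\end{equation}

By (S2) and \eqref{eq:div}, $|\int(Z_1-\kappa)\,Z(\zeta\psi_1)\,d\mu|\le C\alpha\la(B_1)$. Hence $\int\zeta Z_1(Z_1-\kappa)X\psi_1\,d\mu\le C\alpha R$. The factor $Z_1(Z_1-\kappa)$ is at least $1/2$ on $A$. It is at least $-Z_2^2$ everywhere, because $Z_1(\kappa-Z_1)\le\kappa^2-Z_1^2\le Z_2^2$ when $0<Z_1<\kappa$. Therefore
\begin{equation}\label{eq:b1}
\int_AX\psi_1\,d\mu\le C\alpha R+C\int_{B_{1/2}}Z_2^2\,d\mu .
\end{equation}

Since $Y$ and $T$ commute, (S1) gives $\int Z_1T\phi\,d\mu=-\frac12\int Y\phi\,d\sigma$. For $\phi=\zeta\psi_2$ this is bounded in absolute value by $C\alpha\la(B_1)$, as $Y\psi_2=0$. Together with (S3) and \eqref{eq:psi}, this yields
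\[
\int\zeta\,(1-\kappa Z_1)\,T\psi_2\,d\mu\le C\alpha R+6\int\zeta\,T\psi_2\,d\la\le C\alpha R+6\La\int\zeta\,T\psi_2\,d\mu+6\la'(B_1).
\]
The function $1-\kappa Z_1-6\La$ is at least $1-(1-7\La)(1+\La)-6\La\ge0$ everywhere, and at least $1/2$ on $A$. So
\begin{equation}\label{eq:b2}
\int_AT\psi_2\,d\mu\le C\alpha R+C\la'(B_1).
\end{equation}
From \eqref{eq:b1}, \eqref{eq:b2}, \eqref{eq:psi} and \eqref{eq:proj} we get
\[
\mu(A)\le C\mu(A)^{1/2}R+C\int_{B_{1/2}}Z_2^2\,d\mu+C\la'(B_1).
\]
Young's inequality, \eqref{eq:tilt} and \eqref{eq:R} complete the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
Suppose that the statement fails with $\eps_0=1/k$ and $C=k$, for data $p_k,r_k,\La_k,\la_k'$. Put $\eps_k^2=\Ex(p_k,r_k)$. By \eqref{eq:mono}, $\eps_k>0$ and
\[
\La_k^2r_k^2+r_k^{-2}\la_k'(B(p_k,r_k/12))=o(\eps_k^2).
\]
Translate $p_k$ to $0$, apply $\Phi_A$ with $A=G(p_k)^{1/2}$, and dilate by $24/r_k$. The image of $B(p_k,r_k/12)$ contains $B_1$, and the image of $B(p_k,\theta r_k)$ is contained in $B_{1/32}$. Note that $|G-G(p_k)|\le Cr_k$ on $B(p_k,r_k)$. Using \eqref{eq:mass}, and renaming $\La_k$ and $\la'_k$, we obtain systems $(E_k,\mu_k,Z,\la_k)$ in $B_1$ with
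\[
\mu_k(B_1)\le C,\qquad\big||Z|-1\big|\le\La_k,\qquad\la_k\le\La_k\mu_k+\la_k',\qquad\La_k^2+\la_k'(B_1)=o(\eps_k^2).
\]
In particular $\la_k(B_1)=o(\eps_k)$. We may normalize the image $v$ of the optimal vector, since $\big||v|-1\big|\le|Z-v|+\La_k$ pointwise. After a rotation,
\begin{equation}\label{eq:small}
\int_{B_1}\big\{|Z-X|^2+(y-c_k)^2\big\}\,d\mu_k\le C\eps_k^2 .
\end{equation}
As $|y|\le1$, we may take $|c_k|\le1$, and assume $c_k\to c$.

\emph{Step 1: the limit height is affine.} Let $W=(-\frac14,\frac14)^2$ and $Q=\Pi^{-1}(W)\cap\{|y|<\frac14\}$, so that $B_{1/8}\subset Q\subset B_1$. In Steps 1 and 2, slices and projections are taken in $Q$. Choose $\beta\in C_0^\infty(-\frac14,\frac14)$ equal to $1$ on $[-\frac18,\frac18]$, and put
\[
\beta_k(y)=\beta(y)\,(y-c_k),\qquad w_k(x,\tau)=\int\chi_{E_k}(x,y,\tau)\,\beta_k'(y)\,dy .
\]
By (S1), the following identities hold between measures on $W$:
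\[
w_k=\Pi_\#(\beta_kZ_1\mu_k),\qquad\ptl_\tau w_k=\tfrac12\Pi_\#(\beta_k'\sigma_k),\qquad\ptl_xw_k=\Pi_\#\big(\beta_k'\,(Z_2\mu_k-y\sigma_k)\big).
\]
By \eqref{eq:small}, $w_k/\eps_k$ is bounded in $BV(W)$. A subsequence converges in $L^1(W)$ to a function $w$, and $\ptl_\tau w=0$. Since $|\beta_k'-\beta|\le C|y-c_k|$, the measure $\ptl_xw_k-\Pi_\#(\beta Z_2\mu_k)$ has mass $o(\eps_k)$. For $\phi\in C_0^\infty(W)$,
\[
Z(\beta\phi)=\beta\,(\phi_x+2c_k\phi_\tau)+O(|Z-X|+|y-c_k|).
\]
So (S2) and \eqref{eq:small} give $\int\beta Z_2\,(\phi_x+2c_k\phi_\tau)\,d\mu_k=o(\eps_k)$. In the limit, $(\ptl_x+2c\,\ptl_\tau)\ptl_xw=0$. Hence $w=a_0+a_1x$ for some constants $a_0,a_1$.

\emph{Step 2: convergence in measure.} Put $\ell_k=y-c_k-\eps_k(a_0+a_1x)$. Fix $\eta>0$ and let $A_k=B_{1/8}\cap\{|\ell_k|>\eta\eps_k\}$. We claim that $\mu_k(A_k)\to0$.

Let $n_k(x,\tau)$ be the number of left endpoints of the slice of $E_k$. There are at most $1+n_k$ right endpoints. By \eqref{eq:small}, $\mu_k(\{Z_1<1/2\})\to0$, and so $\int_Wn_k\to0$. Thus the area of
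\[
F_k=\{n_k\ge1\}\cup\{|w_k/\eps_k-w|>\eta\}
\]
tends to $0$. If a slice has no left endpoint and has a right endpoint $y$ with $|y|<1/8$, then $w_k=y-c_k$ on that slice. It follows that $A_k\cap\{Z_1\ge1/2\}\subset\Pi^{-1}(F_k)$ up to a $\mu_k$-null set. Hence
\[
\mu_k(A_k)\le\mu_k(\{Z_1<1/2\})+2\int_{F_k}(1+n_k)\,dx\,d\tau\longrightarrow0 .
\]

\emph{Step 3: strong convergence.} We have $T\ell_k=0$, $|\ell_k|+|\nabla_h\ell_k|\le C$, and
\[
\int_{B_1}\big(\ell_k^2+(Z\ell_k)^2\big)\,d\mu_k\le C\eps_k^2,\qquad\int_{B_1}|\ell_k|\,d\la_k\le C\La_k\eps_k+C\la_k'(B_1)=o(\eps_k^2).
\]
Apply Lemma~\ref{lem:sob} to $u=\zeta\ell_k^2$, with $\zeta$ a cut-off function equal to $1$ on $B_{1/8}$. It gives
\[
\int_{A_k}\ell_k^2\,d\mu_k\le C\mu_k(A_k)^{1/2}\eps_k^2+o(\eps_k^2)=o(\eps_k^2).
\]
Since $\eta$ is arbitrary, $\int_{B_{1/8}}\ell_k^2\,d\mu_k=o(\eps_k^2)$.

Up to a factor tending to $1$, the function $\ell_k$ has the form $v_k\wedge z-c_k'$, where $v_k$ is the unit vector in the direction of $(1,\eps_ka_1)$. By \eqref{eq:small}, $\int_{B_1}|Z-v_k|^2d\mu_k\le C\eps_k^2$. Lemma~\ref{lem:cacc}, rescaled to $B_{1/8}$, now gives $\int_{B_{1/32}}|Z-v_k|^2d\mu_k=o(\eps_k^2)$. In the original coordinates these estimates mean that $\Ex(p_k,\theta r_k)=o(\eps_k^2)$. This contradicts $\Ex(p_k,\theta r_k)>\theta^3\eps_k^2$.
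\end{proof}

\section{Main result}\label{sec:main}

\begin{theorem}\label{th:main}
Let $\Om$ be a domain in a three-dimensional contact sub-Riemannian manifold. Let $E\subset\Om$ be a set of locally finite perimeter with prescribed mean curvature $f\in C^0(\Om)$, and let $\mu$ be its perimeter measure.
\begin{enumerate}
\item[(i)] There is a complete admissible family of characteristic curves.
\item[(ii)] For every admissible family $\pi$, $\pi$-almost every curve $\ga$ is of class $C^2$ and has curvature $f$ on an open subset of $[0,L_\ga]$ of full measure.
\item[(iii)] $\mu$-almost every point is an interior point of a characteristic curve of class $C^2$ and curvature $f$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\zeta\ge0$ be smooth with compact support in a chart. By \eqref{eq:div}, the Euclidean divergence of the vector measure $\zeta Z\mu$ is a finite measure, so Smirnov's theorem applies. As the decomposition has no cancellation, the tangent of almost every curve is a.e.\ a positive multiple of $Z$. After reparameterization by $g$-arc length, these curves are characteristic and their length measures add up to $\zeta\mu$. Summing over a partition of unity proves (i).

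To prove (ii), fix a chart $O$ and an open set $O'\Subset O$. It is enough to consider parameters $s$ with $\ga(s)\in O'$. Put $r_j=\theta^j$. For large $m$, consider the Borel set
\[
K_m=\big\{p\in O':\ \Ex(p,r_j)\le\eps_0\ \text{ and }\ \mu(B(p,r_j))\ge c_0r_j^3\ \text{ for all }j\ge m\big\},
\]
where $c_0$ is the constant in Lemma~\ref{lem:curves} below. By that lemma, for $\pi$-a.e.\ $\ga$, almost every such parameter is interior to a compact interval $I$ with $\ga(I)\subset K_m$ for some $m$.

By Lemma~\ref{lem:comm} below, there are smooth $\rr^2$-valued maps $Z^j$, defined near $K_m$, with $Z^j\to Z$ and $Z(Z^j)\to h$ in $L^1(K_m,\mu)$. Here $h$ is the function in \eqref{eq:hor}. By \eqref{eq:adm}, along a subsequence both convergences hold in $L^1(\ga^{-1}(K_m))$ for $\pi$-a.e.\ $\ga$. On an interval $I$ as above, $Z^j\circ\ga$ is Lipschitz with derivative $Z(Z^j)\circ\ga$. Hence $Z\circ\ga\in W^{1,1}(I)$, with derivative $h\circ\ga$.

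Write $\ga=(z,t)$. Since $z'=Z\circ\ga$ a.e., $z$ is $C^1$ on $I$. Then $h\circ\ga$ agrees a.e.\ with a continuous function of $(\ga,z')$, so $z$ is $C^2$. As $t'=-z\wedge z'$, the curve $\ga$ is $C^2$ on $I$. Differentiating $z_i'=g(V_i,\ga')$ and comparing with \eqref{eq:hor}, we find $g(V_i,D_{\ga'}\ga')=-f\,g(V_i,J(\ga'))$ for $i=1,2$. This is \eqref{eq:ode}.

Finally, the set of points with the property in (iii) is analytic, hence $\mu$-measurable. By (ii), almost every curve of a complete family spends zero time outside it. So its complement is $\mu$-null.
\end{proof}

\begin{lemma}\label{lem:curves}
If $c_0>0$ is small enough, the following holds for every admissible family $\pi$ and $\pi$-a.e.\ $\ga$. Almost every $s$ with $\ga(s)\in O'$ has a neighborhood that $\ga$ maps into some $K_m$.
\end{lemma}

\begin{proof}
Let $\delta>0$ be a small constant, chosen below. Call a ball $B(q,s)$ \emph{heavy} if
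\[
s\,\la(B(q,s))\ge\delta\,\mu(B(q,6s)).
\]
For small $\rho$, let $H_\rho$ be the set of $q\in O'$ that are centers of a heavy ball of radius at most $\rho$.

\emph{Step 1: if $m$ is large, $q\in O'\setminus H_{r_m}$ and $\Ex(q,r_m)\le\eps_0$, then $q\in K_m$.}
Suppose $\Ex(q,r_j)\le\eps_0$ for some $j\ge m$. Since $B(q,r_j/12)$ is not heavy, \eqref{eq:mass} gives $\la(B(q,r_j/12))\le C\delta r_j^2$. Proposition~\ref{prop:decay} with $\La=1$ and $\la'=\la$ yields
\[
\Ex(q,r_{j+1})\le\theta^3\eps_0+C(r_j^2+\delta)\le\eps_0,
\]
provided $\delta$ is small and $m$ is large. By induction, the excess bound holds for all $j\ge m$.

Let $\Theta(s)=s^{-3}\mu(B(q,s))$. After rescaling, Lemma~\ref{lem:sob} applied to a cut-off function gives
\begin{equation}\label{eq:dens}
\Theta(s/2)\le C\,\Theta(s)^{3/2}+C\big(1+\Theta(s)^{1/2}\big)\,s^{-2}\la(B(q,s)).
\end{equation}
For $r=6s\le r_m$ we have $\Theta(s)\le6^3\Theta(r)$ and $s^{-2}\la(B(q,s))\le6^3\delta\,\Theta(r)$. So, if $\Theta(r)<c_0$ and $c_0,\delta$ are small,
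\[
\Theta(r/12)\le C(c_0^{1/2}+\delta)\,\Theta(r)\le12^{-3}\,\Theta(r).
\]
Iterating, $\Theta(12^{-k}r)\le12^{-3k}c_0$ for all $k$. But $\la\ge\Leb$ and the absence of heavy balls imply $\Theta(6s)\ge s^2/C$ for all small $s$, a contradiction. Hence $\Theta(r)\ge c_0$ for all $r\le r_m$.

\emph{Step 2: for $\pi$-a.e.\ $\ga$, the set $F_\ga=\bigcap_{\rho>0}\overline{\ga([0,L_\ga])\cap H_\rho}$ is finite.}
By Vitali's covering lemma, there are disjoint heavy balls $B(q_i,s_i)$, with $s_i\le\rho$, such that the balls $B(q_i,5s_i)$ cover $H_\rho$. If $L_\ga\ge\rho$, let $N_\rho(\ga)$ be the number of these larger balls met by $\ga$. Otherwise put $N_\rho(\ga)=0$. Characteristic curves are $2$-Lipschitz for $d$ in the chart. So a curve with $L_\ga\ge\rho$ that meets $B(q_i,5s_i)$ spends time at least $s_i/2$ in $B(q_i,6s_i)$. By \eqref{eq:adm},
\[
\int N_\rho\,d\pi\le\sum_i\frac{2\mu(B(q_i,6s_i))}{s_i}\le\frac2\delta\,\la(O).
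\]
By Fatou's lemma, $\liminf_kN_{1/k}(\ga)<\infty$ for $\pi$-a.e.\ $\ga$. If $F_\ga$ contains $n$ distinct points, then $N_\rho(\ga)\ge n$ for all small $\rho$. This proves the claim.

\emph{Step 3.} A curve of unit speed spends zero time in a finite set. Thus, for $\pi$-a.e.\ $\ga$ and a.e.\ $s_0$ with $p=\ga(s_0)\in O'$, the point $p$ satisfies \eqref{eq:blowup} and is not in $F_\ga$. Choose $m$ so large that $32\,\Ex(p,2r_m)\le\eps_0$ and $\ga(s)\notin H_{r_m}$ for $s$ near $s_0$. By \eqref{eq:mono} and Step 1, $\ga(s)\in K_m$ for $s$ near $s_0$.
\end{proof}

In the next two lemmas $K=K_m$ is fixed and $j>m$. By \eqref{eq:mass}, $\mu(B(p,2r_j))\le Cr_j^3$ for $p\in K$. Therefore
\begin{equation}\label{eq:upper}
\mu(K\cap B(q,r_j))\le Cr_j^3\qquad\text{for all }q\in O.
\end{equation}

\begin{lemma}\label{lem:mean}
$\int_Ke(p,r_j)\,d\mu(p)=o(r_j)$ as $j\to\infty$.
\end{lemma}

\begin{proof}
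Let $I_j=\int_K\Ex(p,r_j)\,d\mu(p)$. For $\La\ge1$, put $\la_\La=(C_0-\La|N_h|)^+d\Sg$. Then $\la\le\La\mu+\la_\La+\Leb$ by \eqref{eq:lambda}. Since $\Sg_0$ has zero area, $\la_\La(O)\to0$ as $\La\to\infty$. We integrate \eqref{eq:decay} over $K$, with $\la'=\la_\La+\Leb$. By Fubini's theorem and \eqref{eq:upper},
\[
\frac{I_{j+1}}{r_{j+1}}\le\theta^2\,\frac{I_j}{r_j}+C\La^2r_j+C\la_\La(O),
\]
with $C$ independent of $\La$. Hence $\limsup_jI_j/r_j\le C\la_\La(O)$ for every $\La$, that is, $I_j=o(r_j)$.

For $p\in K$, let $(v_i,c_i)$ realize $\Ex(p,r_i)$. We compare two consecutive pairs on $B(p,r_{i+1})$, whose measure is at least $c_0r_{i+1}^3$. Using \eqref{eq:mono}, we get
\[
|v_i-v_{i+1}|+r_i^{-1}|c_i-c_{i+1}|\le C\,\Ex(p,r_i)^{1/2},\qquad|c_i|\le Cr_i .
\]
If $\sum_i\Ex(p,r_i)^{1/2}<\infty$, then $v_i$ converges to a vector $v(p)$, and $c_i\to0$. Summing these inequalities and using $\mu(B(p,r_j))\le Cr_j^3$, we obtain
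\begin{equation}\label{eq:tele}
e(p,r_j;v(p),0)^{1/2}\le C\sum_{i\ge j}\Ex(p,r_i)^{1/2}.
\end{equation}
If moreover $e(p,r)\to0$, the lower density bound forces $v(p)=Z(p)$. So by \eqref{eq:blowup}, the right side of \eqref{eq:tele} bounds $e(p,r_j)^{1/2}$ for a.e.\ $p\in K$. By Minkowski's inequality,
\[
\Big(\int_Ke(p,r_j)\,d\mu\Big)^{1/2}\le C\sum_{i\ge j}I_i^{1/2}=o(r_j^{1/2}).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:comm}
There are smooth $\rr^2$-valued maps $Z^j$, each defined in a neighborhood of $K$, such that $Z^j\to Z$ and $Z(Z^j)\to h$ in $L^1(K,\mu)$.
\end{lemma}

\begin{proof}
Take $0\le\phi\in C_0^\infty(B_1)$ equal to $1$ on $B_{1/2}$. Put $\phi_j(p,q)=\phi(\delta_{1/r_j}(p^{-1}q))$ and
\[
m_j(p)=\int\phi_j(p,q)\,d\mu(q),\qquad\mathcal{A}_ju(p)=\frac1{m_j(p)}\int\phi_j(p,q)\,u(q)\,d\mu(q),\qquad Z^j=\mathcal{A}_jZ .
\]
On $K$ we have $m_j\ge r_j^3/C$, so $Z^j$ is smooth near $K$. By \eqref{eq:upper}, the operators $\mathcal{A}_j:L^1(O,\mu)\to L^1(K,\mu)$ are uniformly bounded. By density of continuous functions, $\mathcal{A}_ju\to u$ in $L^1(K,\mu)$ for every $u\in L^1(O,\mu)$. In particular $Z^j\to Z$.

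Let $Z_p$ and $Z_q$ denote differentiation along $Z(p)$ in the variable $p$ and along $Z(q)$ in the variable $q$. Write $\xi=z(q)-z(p)$. The operator $Z_p+Z_q$ maps $p^{-1}q=(\xi,\ t(q)-t(p)+z(p)\wedge z(q))$ to
\[
\big(Z(q)-Z(p),\ (Z(p)+Z(q))\wedge\xi\big).
\]
Hence
\begin{equation}\label{eq:kernel}
|(Z_p+Z_q)\phi_j|\le\frac C{r_j}\Big(|Z(q)-Z(p)|+\frac{|Z(p)\wedge\xi|}{r_j}\Big).
\end{equation}
Differentiating the quotient that defines $Z^j$ gives
\[
Z(Z^j)(p)=\frac1{m_j(p)}\int\big(Z(q)-Z^j(p)\big)\,Z_p\phi_j\,d\mu(q).
\]
We write $Z_p=(Z_p+Z_q)-Z_q$ and apply \eqref{eq:hor} and \eqref{eq:div} to the test function $\phi_j(p,\cdot)$. Recalling that $\sigma=a\mu$, we find
\begin{equation}\label{eq:comm}
Z(Z^j)=\mathcal{A}_jh+\big(\mathcal{A}_j(aZ)-Z^j\mathcal{A}_ja\big)+R_j,
\end{equation}
where
\[
R_j(p)=\frac1{m_j(p)}\int\big(Z(q)-Z^j(p)\big)\,(Z_p+Z_q)\phi_j\,d\mu(q).
\]
The first term in \eqref{eq:comm} tends to $h$ in $L^1(K,\mu)$. The second tends to $0$, because $a\in L^1$ and $Z^j$ is bounded and converges to $Z$ in measure. For $p\in K$ we have $|Z^j(p)-Z(p)|\le Ce(p,r_j)^{1/2}$. So \eqref{eq:kernel} and the Cauchy--Schwarz inequality give
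\begin{equation}\label{eq:rem}
|R_j(p)|\le C\,e(p,r_j)/r_j .
\end{equation}
By Lemma~\ref{lem:mean}, $R_j\to0$ in $L^1(K,\mu)$.
\end{proof}

\section{Consequences and examples}\label{sec:cons}

If $f\in C^k$, solutions of \eqref{eq:ode} are of class $C^{k+2}$. This applies in particular to critical points of the perimeter \emph{under a volume constraint}, meaning that $P(\varphi_s(E),B)$ has derivative zero at $s=0$ whenever $\int_E\divv U\,dM=0$.

\begin{corollary}
Let $E$ be a set of locally finite perimeter that is a critical point of the perimeter in $\Om$, with or without a volume constraint. There is a constant $H_0$, equal to zero in the unconstrained case, such that $\mu$-almost every point is interior to a $C^\infty$ characteristic curve of curvature $H_0$. In $\hh^1$ these curves are horizontal segments or horizontal lifts of circular arcs.
\end{corollary}

\begin{proof}
Only the constrained case with $\mu\neq0$ needs an argument. Any horizontal field can be modified away from a given point, by adding a horizontal field, so that $\int_E\divv U\,dM=0$. The proof of Proposition~\ref{prop:first} then shows that $\chi_E\in BV_{loc}$ and that $\Sg_0$ has zero area. So the first variation of the perimeter exists for all $U$ and is linear in $U$. It vanishes on the kernel of $U\mapsto\int_E\divv U\,dM$, so it is a constant multiple $H_0$ of this functional. Now apply Theorem~\ref{th:main} with $f=H_0$.
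\end{proof}

The next result gives a condition under which no curve is exceptional.

\begin{proposition}\label{prop:C1}
Let $E$ have prescribed mean curvature $f\in C^0(\Om)$, and let $p\in\ptl E$. Assume that $|N_h|$ is essentially bounded away from zero near $p$, and that $\liminf_{r\to0}\Ex(p,r)=0$. Then, near $p$, the field $Z$ has a representative on $\ptl E$ that is Lipschitz for $d$. For this representative, every characteristic curve near $p$ is of class $C^2$ and has curvature $f$.
\end{proposition}

\begin{proof}
In a small neighborhood of $p$ we have $C_0\,d\Sg\le\La\mu$ for some $\La\ge1$, and $a$ is bounded. By \eqref{eq:mono}, there are arbitrarily large $m$ such that $\Ex(q,r_m)\le\eps_0$ for all $q\in B(p,r_m)$. Iterating \eqref{eq:decay} with $\la'=\Leb$, we get $\Ex(q,r_j)\le\min\{\eps_0,Cr_j^2\}$ for these $q$ and all $j\ge m$.

The quadruple $(E,\mu,Z,\La\mu)$ is also a system near $p$. For it, \eqref{eq:dens} gives $\Theta(s/2)\le C(\Theta(s)^{1/2}+\La s)\,\Theta(s)$ for small $s$. Hence, if $\Theta(s)$ is below a fixed positive constant at one small scale, then $\Theta(2^{-k}s)\to0$. By \eqref{eq:blowup} this happens only for a $\mu$-null set of centers. The remaining centers are dense in $\ptl E$, so $\mu(B(q,s))\ge s^3/C$ for all $q\in\ptl E$ near $p$ and all small $s$. After decreasing $c_0$, all these points belong to a single set $K_m$.

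We take as representative of $Z$ the vector $v(q)$ in \eqref{eq:tele}. Then $e(q,r)\le Cr^2$ for small $r$. Comparing $Z(q)$ and $Z(q')$ on the ball $B(q,d(q,q'))$ gives $|Z(q)-Z(q')|\le Cd(q,q')$. In particular $h$ is continuous on $\ptl E$ near $p$. By \eqref{eq:comm} and \eqref{eq:rem}, $Z^j\to Z$ and $Z(Z^j)\to h$ uniformly there. The argument for Theorem~\ref{th:main}(ii) now applies to every characteristic curve.
\end{proof}

Suppose that $\ptl E$ is a $C^1$ surface and $p\notin\Sg_0$. Then $N_h$ and $Z$ are continuous near $p$, $\mu(B(p,r))\le Cr^3$, and $Z(p)\wedge(z-z(p))=o(r)$ on $\ptl E\cap B(p,r)$. So $e(p,r)\to0$, and Proposition~\ref{prop:C1} recovers \cite[Thm.~4.1]{GR}.

We finish by showing that neither exception in Theorem~\ref{th:main}(ii) can be removed. Both examples are in $\hh^1$, with $X,Y$ orthonormal.

\begin{example}[Exceptional curves]\label{ex:envelope}
Let $k:\rr\to\rr$ be increasing, bi-Lipschitz, and of class $C^1$ on no interval. Choose $y_0,\tau_0$ with $y_0'=k$ and $\tau_0'=2y_0$. In the coordinates $(x,y,\tau)$, the curve $\Ga(b)=(b,y_0(b),\tau_0(b))$ is horizontal, and it is $C^2$ on no interval. Its horizontal tangent lines sweep out the surface
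\[
\Psi(x,b)=\big(x,\ y_0(b)+k(b)(x-b),\ \tau_0(b)+2y_0(b)(x-b)+k(b)(x-b)^2\big).
\]
The map $\Psi$ is locally Lipschitz, and its last component has $b$-derivative $k'(b)(x-b)^2$. Hence $\Pi\circ\Psi$ is a homeomorphism of $\rr^2$, locally bi-Lipschitz off $\{x=b\}$. (This is the Tait--Kneser property of osculating parabolas, see \cite{GTT}.) So the surface is the intrinsic graph $\{y=u(x,\tau)\}$ of a continuous function $u$ on $\rr^2$, and it has locally finite Riemannian area.

Let $E=\{y<u\}$. We have $\Psi^*\omega_0=k'(b)(x-b)^2\,db$. Thus $\Sg_0$ has zero area, and
\[
Z=\frac{X+k(b)\,Y}{(1+k(b)^2)^{1/2}}
\]
is continuous on $\ptl E$. Parameterized by arc length, $\Ga$ is a characteristic curve.

It remains to check that $E$ has prescribed mean curvature $0$. The vector $\omega_0(e_2)e_1-\omega_0(e_1)e_2$ has components $(dx_i\wedge\omega_0)(e_1,e_2)$, and the forms $dx_i\wedge\omega_0$ are closed. By \eqref{eq:area}, Cartan's formula and an integration by parts, the first variation of the perimeter is
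\[
\sum_i\int_{\rr^2}Z_i\,\Psi^*\mathcal{L}_U(dx_i\wedge\omega_0)=-\sum_i\int_{\rr^2}dZ_i\wedge\Psi^*\big(dx_i(U)\,\omega_0-\omega_0(U)\,dx_i\big).
\]
Both $dZ_i$ and $\Psi^*\omega_0$ are multiples of $db$, so their product vanishes. Moreover $\sum_idZ_i\wedge\Psi^*dx_i=(Z_1'+kZ_2')\,db\wedge dx=0$, because $|Z|=1$. Hence the first variation is zero.
\end{example}

\begin{example}[Exceptional parameters]\label{ex:corners}
Let $F\subset\rr$ be a compact null set. Choose $F'\subset\rr\setminus F$ whose set of accumulation points is $F$. Let $w_0$ be a smooth function on $\rr\setminus F$ with zero set $F'$, affine and non-constant near each of its zeros. Take a locally finite partition of unity $\{\zeta_i\}$ of $\rr\setminus F$ by compactly supported smooth functions that are constant near each point of $F'$. If $\eta_i>0$ decrease fast enough, then $w=\sum_i\eta_i\zeta_iw_0$ belongs to $C^2(\rr)$. Its zero set is $F\cup F'$, its second derivative vanishes there, and $w'\ne0$ on $F'$. Put
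\[
E=\{|y|<|w(x)|\},\qquad f=-\operatorname{sgn}(w)\,\frac{w''}{(1+(w')^2)^{3/2}}.
\]
The function $f$ is continuous. Up to a set of zero area, $\Sg$ is the disjoint union of the two vertical $C^2$ surfaces $y=\pm w(x)$. On each of them $S=T$, and the curvature vector of the corresponding plane curve equals $fN$ almost everywhere. An integration by parts on each surface gives \eqref{eq:first}. So $E$ has prescribed mean curvature $f$.

Consider the horizontal lifts of the plane curve $y=|w(x)|$ over a compact interval containing $F$ in its interior. They are characteristic curves and vertical translates of one another. With Lebesgue measure on the translation parameter, they form a non-zero admissible family. Each has a corner over every point of $F'$ inside the interval, and so it is not $C^1$ near any point over $F$. In particular, the exceptional set of parameters in Theorem~\ref{th:main}(ii) can have Hausdorff dimension one.
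\end{example}

\begin{thebibliography}{99}

\bibitem{ACP} G.~Alberti, M.~Cs\"ornyei, and D.~Preiss. Structure of null sets in the plane and applications. In \emph{European Congress of Mathematics (Stockholm, 2004)}, pages 3--22. Eur. Math. Soc., 2005.

\bibitem{Al} W.~K. Allard. On the first variation of a varifold. \emph{Ann. of Math. (2)}, 95:417--491, 1972.

\bibitem{AFP} L.~Ambrosio, N.~Fusco, and D.~Pallara. \emph{Functions of bounded variation and free discontinuity problems}. Oxford University Press, 2000.

\bibitem{CCM} L.~Capogna, G.~Citti, and M.~Manfredini. Regularity of non-characteristic minimal graphs in the Heisenberg group $\hh^1$. \emph{Indiana Univ. Math. J.}, 58(5):2115--2160, 2009.

\bibitem{CHY} J.-H. Cheng, J.-F. Hwang, and P.~Yang. Regularity of $C^1$ smooth surfaces with prescribed $p$-mean curvature in the Heisenberg group. \emph{Math. Ann.}, 344(1):1--35, 2009.

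\bibitem{DP} G.~De~Philippis and A.~Pigati. Michael--Simon inequality for anisotropic energies close to the area via multilinear Kakeya-type bounds. arXiv:2601.10647.

\bibitem{DL} R.~J. DiPerna and P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.}, 98:511--547, 1989.

\bibitem{FSS} B.~Franchi, R.~Serapioni, and F.~Serra~Cassano. Rectifiability and perimeter in the Heisenberg group. \emph{Math. Ann.}, 321(3):479--531, 2001.

\bibitem{Ga} M.~Galli. The regularity of Euclidean Lipschitz boundaries with prescribed mean curvature in three-dimensional contact sub-Riemannian manifolds. arXiv:1507.07181.

\bibitem{GR} M.~Galli and M.~Ritor\'e. Regularity of $C^1$ surfaces with prescribed mean curvature in three-dimensional contact sub-Riemannian manifolds. arXiv:1501.07246.

\bibitem{GTT} \'E.~Ghys, S.~Tabachnikov, and V.~Timorin. Osculating curves: around the Tait--Kneser theorem. \emph{Math. Intelligencer}, 35(1):61--66, 2013.

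\bibitem{GiR} G.~Giovannardi and M.~Ritor\'e. Regularity of Lipschitz boundaries with prescribed sub-Finsler mean curvature in the Heisenberg group $\hh^1$. arXiv:2010.14882.

\bibitem{Ma} F.~Maggi. \emph{Sets of finite perimeter and geometric variational problems}. Cambridge University Press, 2012.

\bibitem{NS} S.~Nicolussi~Golo and F.~Serra~Cassano. The Bernstein problem for Lipschitz intrinsic graphs in the Heisenberg group. arXiv:1809.04586.

\bibitem{NSV} S.~Nicolussi~Golo, F.~Serra~Cassano, and M.~Vedovato. The Bernstein problem for Sobolev intrinsic graphs in the Heisenberg group. arXiv:2508.13717.

\bibitem{Pa} S.~D. Pauls. $H$-minimal graphs of low regularity in $\hh^1$. \emph{Comment. Math. Helv.}, 81(2):337--381, 2006.

\bibitem{Sm} S.~K. Smirnov. Decomposition of solenoidal vector charges into elementary solenoids, and the structure of normal one-dimensional flows. \emph{St. Petersburg Math. J.}, 5(4):841--867, 1994.

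\end{thebibliography}

\end{document}
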